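\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ex}{\mathcal{X}}

\title[Crystalline surface diffusion in 3D]{Crystalline surface diffusion in three dimensions:\\ global weak solutions, uniqueness of faceted motions\\ and facet breaking}
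\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study anisotropic surface diffusion in $\R^3$ without any smoothness or ellipticity of the surface tension. For every norm and every initial set of finite perimeter, a variational time discretization produces a weak solution defined for all times. If the Wulff shape is a simple polytope, we prove that every weak solution starting from a convex polyhedron of the same type coincides with the faceted motion of Carter, Roosen, Cahn and Taylor, as long as a Cheeger-type inequality holds strictly on each facet. Flows with smooth anisotropies converge to this motion at an algebraic rate. The non-strict inequality is necessary. In particular, such polyhedra close to the Wulff shape stay polyhedral forever and converge exponentially, whereas a long box immediately ceases to be a box.

\vskip5pt\noindent
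\textsc{Keywords}: Surface diffusion; crystalline anisotropy; weak--strong uniqueness; facet breaking.

\vskip5pt\noindent
\textsc{AMS subject classifications}: 53E40; 49Q20; 35A02; 74N05.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A small crystal, or a void inside a crystal, changes its shape mainly through the migration of atoms along its surface. In the continuum description of Mullins \cite{Mu}, the region $E_t\subset\R^3$ moves according to
\begin{equation}\label{eq:law}
V_t=\Delta_{\pa E_t}\mu_t\quad\text{on }\pa E_t ,
\end{equation}
where $V_t$ is the outer normal velocity and the chemical potential $\mu_t$ is the first variation of the free energy. We take as free energy the anisotropic perimeter
\[
P_\sigma(E)=\int_{\pa^*E}\sigma(\nu_E)\,d\Ha^2 ,
\]
where $\sigma$ is a norm. Then \eqref{eq:law} becomes
\begin{equation}\label{eq:main}
V_t=\Delta_{\pa E_t}\mu_t,\qquad \mu_t=\div_{\pa E_t}\zeta_t,\qquad \zeta_t\in\pa\sigma(\nu_{E_t}).
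\end{equation}
Faceted crystals are modelled by \emph{crystalline} norms, whose Wulff shape is a polytope. For these norms the subdifferential $\pa\sigma$ is multivalued, and \eqref{eq:main} is a nonlocal fourth order differential inclusion.

Let us recall what is known for smooth and uniformly elliptic $\sigma$. Classical solutions exist for short times; see \cite{EMS} for the isotropic case, and \cite{FFLM,FJM18,FJM20} for models with elasticity, with and without curvature regularization. They can pinch off in finite time \cite{Wh}. Cahn and Taylor \cite{CT} proposed to construct the flow by successive minimizations. That their scheme recovers classical solutions in $\R^3$ was shown in \cite{CFJK} for the area functional. Kubin and Kubin \cite{KK}, whose work is our starting point, extended this to smooth anisotropies and an elastic term. Kroemer and Laux \cite{KL} introduced a notion of weak solution of the isotropic flow, and proved weak--strong uniqueness in the plane and, in higher dimensions, for stationary solutions.

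Much less is known in the crystalline case, which was one of the motivations of \cite{CT}. Carter, Roosen, Cahn and Taylor \cite{CRCT} proposed that each facet should translate parallel to itself, driven by a continuous potential whose mean over the facet is its weighted mean curvature. For a polyhedron $K_h=\{x: x\cdot n_i\le h_i\text{ for all }i\}$ with facets $F_i$, this is the system of ordinary differential equations
\begin{equation}\label{eq:crct}
h_i'=\Delta_{\pa K_h}\mu\ \text{ on }F_i,\qquad \int_{F_i}\mu\,d\Ha^2=\frac{\pa}{\pa h_i}P_\sigma(K_h).
\end{equation}
Rigorous results are available for periodic graph-like curves \cite{GG} and for the fourth order total variation flow, in which the Laplacian is that of a fixed flat space; see \cite{GKL} and the survey \cite{GP}. For the second order crystalline mean curvature flow, facets may break in three dimensions \cite{BNP}, and well-posedness rests on the comparison principle \cite{CMNP,GP}, which \eqref{eq:main} does not satisfy. We are not aware of any existence or uniqueness theorem for \eqref{eq:main} in $\R^3$ with a crystalline norm, nor of any result relating it to \eqref{eq:crct}.

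In this paper we first introduce a notion of weak solution of \eqref{eq:main} for an arbitrary norm. We show in Theorem~\ref{thm:exist} that weak solutions exist for all times and for all initial sets of finite perimeter, and that they are closed under convergence of the norm. They are obtained from a scheme in the spirit of \cite{CT}, in which the perimeter is replaced by its Moreau--Yosida envelope.

Our main result is Theorem~\ref{thm:main}. Let $\varphi$ be a crystalline norm whose Wulff shape $W$ is a simple polytope, such as a cube, a hexagonal prism or a truncated octahedron. Let $K_t$, $t\in[0,T]$, be convex polyhedra with the same normal fan as $W$ that solve \eqref{eq:crct}. We call $K_t$ \emph{stable} if, for some $c_*>0$,
\begin{equation}\label{eq:introstab}
P_i(A)-\int_A\mu\,d\Ha^2\ge c_*\min\{|A|,|F_i\setminus A|\}\qquad\text{for all $i$ and all }A\subset F_i .
\end{equation}
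Here $P_i$ is the planar perimeter whose Wulff shape is the $i$-th facet of $W$. If every $K_t$ is stable, then every weak solution $E_t$, for every norm $\sigma$, satisfies
\[
\sup_{t\le T}|E_t\Delta K_t|^2\le C\Big(|E_0\Delta K_0|+|P_\sigma(E_0)-P_\varphi(K_0)|+\|\sigma-\varphi\|_{L^\infty(\Sp)}^{1/2}\Big),
\]
provided the right-hand side is small. Thus the faceted motion is the only weak solution with its initial datum, and it is the limit of the flows with smooth anisotropies. The hypothesis is sharp up to the borderline case: a weak solution made of such polyhedra must solve \eqref{eq:crct} and satisfy \eqref{eq:introstab} with $c_*=0$ (Theorem~\ref{thm:nec}). Both alternatives occur. Near the Wulff shape stability holds for all times, while a long box violates \eqref{eq:introstab} with $c_*=0$, so that \eqref{eq:crct} gives the wrong evolution.

The proof uses a relative energy, as in \cite{FHLS,HL,KL}. The difficulty is that a crystalline energy does not control the operator $\Delta_{\pa E}$. If an edge of a polyhedron is cut off at depth $d$, volume and energy change by $O(d^2)$, but the conductance of the surface changes by an amount of order $d$. The errors in the relative energy inequality are then as large as the square root of the relative energy, which is useless for uniqueness. We show that such cuts are incompatible with the relation $\mu=\div\zeta$ unless the dissipation is large (Proposition~\ref{prop:area}). The test field used for this purpose varies on the scale of the relative energy itself. A second ingredient is a linear coercivity estimate modulo parallel polyhedra (Proposition~\ref{prop:coer}). For the Wulff shape such an estimate is due to Figalli and Zhang \cite{FZ}, and slicing by homothetic copies is used for a related planar inequality in \cite{Ne}.

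We do not include the elastic term of \cite{KK}, since the stress is in general unbounded at the edges of a polyhedral void. Uniqueness for nonconvex polyhedra, and after a facet has broken, remains open.

Section~\ref{sec:not} fixes the notation, and Section~\ref{sec:prel} studies the system \eqref{eq:crct} and the stability condition. Weak solutions are defined and constructed in Section~\ref{sec:set}. Sections~\ref{sec:min} and~\ref{sec:est} contain the estimates at a fixed time, from which the main theorem is deduced in Section~\ref{sec:proof}. Section~\ref{sec:cons} treats consistency of the scheme, long time behaviour and facet breaking.

\section{Notation and definitions}\label{sec:not}

For $\nu\in\Sp$ we set $\Pi_\nu=I-\nu\otimes\nu$, and for a vector field $X$ we set $(DX)_{ij}=\pa_jX_i$. The symbol $|\cdot|$ denotes volume or area, according to the context. We write $\rho_\eps$ for a standard radial mollifier supported in $B_\eps$, and $\overline\R=[-\infty,\infty]$. The letters $c,C$ denote positive constants that may change from one occurrence to the next.

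\subsection{Sets of finite anisotropic perimeter}
Sets of finite perimeter are always assumed to have finite volume; we refer to \cite{AFP,Ma} for their theory. The Wulff shape of a norm $\sigma$ is $W_\sigma=\{\zeta:\zeta\cdot\nu\le\sigma(\nu)\text{ for all }\nu\}$, and $\pa\sigma(\nu)=\{\zeta\in W_\sigma:\zeta\cdot\nu=\sigma(\nu)\}$. If $\sigma\in C^1(\R^3\setminus\{0\})$, the first variation of $P_\sigma$ along $X\in C^1_c(\R^3;\R^3)$ is
\begin{equation}\label{eq:firstvar}
\int_{\pa^*E}\big(\sigma(\nu_E)\div X-\nu_E\cdot DX\,\nabla\sigma(\nu_E)\big)\,d\Ha^2 .
\end{equation}

\subsection{Admissible polyhedra}
In the whole paper $\sigma$ is an arbitrary norm, while $\varphi$ is a fixed norm whose Wulff shape $W$ is a \emph{simple} polytope: exactly three facets meet at each vertex. Let $n_1,\dots,n_N$ be the outer unit normals of $W$, let $\gamma_i=\varphi(n_i)$, and let $W_i=\pa\varphi(n_i)$ be the facets. We fix a point $z_i$ in the relative interior of each $W_i$.

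For $h\in\R^N$ let $K_h=\{x:x\cdot n_i\le h_i\text{ for all }i\}$, so that $W=K_\gamma$. We call $K_h$ \emph{admissible} if it has the same normal fan as $W$. Because $W$ is simple, the corresponding $h$ form an open set $\mathcal A$; see \cite[Chapters 2 and 5]{Sc} for this and the following facts. For $h\in\mathcal A$ we write $\Sigma_h=\pa K_h$, we denote the facets by $F_i=F_i(h)$, and we set
\[
p(h)=P_\varphi(K_h)=\sum_i\gamma_i|F_i(h)| .
\]
For $\eta\perp n_i$ let $\varphi_i(\eta)=\max_{z\in W_i}z\cdot\eta$. If $A$ has finite perimeter in a plane orthogonal to $n_i$, with outer normal $\eta$ in that plane, we put
\[
P_i(A)=\int_{\pa^*A}\varphi_i(\eta)\,d\Ha^1 .
\]
The volume $|K_h|$ is a homogeneous cubic polynomial on $\mathcal A$ with $\pa_i|K_h|=|F_i|$, and $F_i(h+t\gamma)=F_i(h)+tW_i$ for $t\ge0$. Hence
\begin{equation}\label{eq:dp}
\pa_ip(h)=\sum_j\gamma_j\pa_j|F_i|=P_i(F_i),\qquad \sum_ih_iP_i(F_i)=2p(h).
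\end{equation}

Let $\theta_h:\Sigma_h\to\pa W$ be the piecewise affine homeomorphism induced by the barycentric subdivisions. It maps each face onto the corresponding face, it depends continuously on $h$, and it is Lipschitz locally uniformly in $h$. If $\theta:F_i\to W_i$ is any Lipschitz map sending sides to corresponding sides, then $\theta\cdot\eta=\varphi_i(\eta)$ on $\pa F_i$. The planar divergence theorem therefore gives
\begin{equation}\label{eq:excess}
P_i(A)-\int_A\div\theta=\int_{\pa^*A\setminus\pa F_i}\big(\varphi_i(\eta)-\theta\cdot\eta\big)\,d\Ha^1\qquad\text{for }A\subset F_i .
\end{equation}

\section{Preliminary results}\label{sec:prel}

Fix $h^0\in\mathcal A$. We call a field $Y\in C^\infty_c(\R^3;\R^3)$ \emph{flat} if, for each $i$, the function $Y\cdot n_i$ is constant in a neighbourhood of $F_i(h^0)$. If these constants are $\gamma_i$ and $Y$ takes values in $W$, we call $Y$ a \emph{flat calibration}.

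\begin{lemma}\label{lem:Y}
There are flat fields $Y_k$, depending linearly on $k\in\R^N$, such that $Y_k\cdot n_i=k_i$ in a fixed neighbourhood of $F_i(h^0)$ and $Y_\gamma$ is a flat calibration. For $h,h'$ near $h^0$, the diffeomorphism $\mathrm{id}+Y_{h'-h}$ maps each face of $K_h$ onto the corresponding face of $K_{h'}$, and
\begin{equation}\label{eq:divY}
\sum_i\gamma_i\int_{F_i(h)}\div Y_k\,d\Ha^2=\sum_ik_iP_i(F_i(h)).
\end{equation}
\end{lemma}

\begin{proof}
For a vertex $y$ of $K_{h^0}$, let $x_y(k)$ be the solution of $x\cdot n_i=k_i$ for the three facets containing $y$, and let $O_y$ be the complement of the union of the other facets. The open sets $O_y$ cover $\Sigma_{h^0}$. Choose nonnegative $\beta_y\in C^\infty_c(O_y)$ with $\sum\beta_y\le1$ and with equality near $\Sigma_{h^0}$. Then $Y_k=\sum\beta_yx_y(k)$ has the first two properties.

Let $x$ be near $\Sigma_h$ and $x'=x+Y_{h'-h}(x)$. For each $i$, the numbers $h_i-x\cdot n_i$ and $h'_i-x'\cdot n_i$ are either equal or both positive. This proves the statement on the faces. Since $\div Y_k$ equals the tangential divergence on $F_i$, formula \eqref{eq:divY} follows by differentiating $p(h+tk)$ and using \eqref{eq:dp}.
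\end{proof}

For $h\in\mathcal A$, let $\mu_h\in H^1(\Sigma_h)$ be the minimizer of the Dirichlet integral under the constraints
\begin{equation}\label{eq:constr}
\int_{F_i}\mu_h\,d\Ha^2=P_i(F_i),\qquad i=1,\dots,N .
\end{equation}
The distribution $\Delta_{\Sigma_h}\mu_h$ is a function, equal to a constant $v_i(h)$ on each $F_i$.

\begin{lemma}\label{lem:mu}
The map $v:\mathcal A\to\R^N$ is smooth. If $T_h=\mathrm{id}+Y_{h-h^0}$, then for $h,h'$ near $h^0$
\[
\|\mu_h\|_{W^{1,\infty}(\Sigma_h)}\le C,\qquad\|\mu_h\circ T_h-\mu_{h'}\circ T_{h'}\|_{L^\infty(\Sigma_{h^0})}\le C|h-h'| .
\]
\end{lemma}

\begin{proof}
The pair $(\mu_h\circ T_h,v(h))$ solves a linear problem in $H^1(\Sigma_{h^0})\times\R^N$. Its operator is invertible by the Poincar\'e inequality and depends smoothly on $h$, so the pair is smooth in $h$.

Away from the vertices, $\Sigma_h$ is locally isometric to the plane. Near a vertex it is a cone of total angle $2\pi a$, where $a$ does not depend on $h$ and $a<1$ by convexity. By Fourier expansion, the Dirichlet integral of a harmonic function on the ball of radius $r$ about the vertex is at most $(r/R)^{2/a}$ times that on the ball of radius $R\ge r$. By harmonic replacement, the Dirichlet integral $\Phi(r)$ of $\mu_h$ on these balls satisfies
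\[
\Phi(r)\le2(r/R)^{2/a}\Phi(R)+CR^4 .
\]
Since $2<\min\{2/a,4\}$, iteration gives $\Phi(r)\le Cr^2$. A point at distance $r$ from the vertex is the centre of a flat disc of radius $cr$, and the interior gradient estimate on this disc gives $|\nabla\mu_h|\le C$.

Finally, the difference $\mu_h\circ T_h-\mu_{h'}\circ T_{h'}$ is $O(|h-h'|)$ in $H^1$. In bi-Lipschitz charts it solves a uniformly elliptic equation in divergence form, with right-hand side $\div G+g$ and $\|G\|_\infty+\|g\|_\infty\le C|h-h'|$. We conclude by \cite[Theorem 8.17]{GT}.
\end{proof}

\begin{definition}\label{def:stable}
A \emph{polyhedral flow} is a solution in $\mathcal A$ of $h'=v(h)$. We call $h\in\mathcal A$, or $K_h$, \emph{stable} if there is $c_*>0$ such that
\begin{equation}\label{eq:stable}
P_i(A)-\int_A\mu_h\,d\Ha^2\ge c_*\min\{|A|,|F_i\setminus A|\}
\end{equation}
for every $i$ and every $A\subset F_i$ of finite perimeter. We call it \emph{semistable} if \eqref{eq:stable} holds with $c_*=0$. The set of stable $h$ is denoted by $\mathcal S$.
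\end{definition}

\begin{lemma}\label{lem:open}
The set $\mathcal S$ is open and contains $\gamma$.
\end{lemma}

\begin{proof}
Since $P_i(W_i)=2|W_i|$, we have $\mu_\gamma=2$. The planar Wulff inequality $P_i(A)\ge2|W_i|^{1/2}|A|^{1/2}$ then gives \eqref{eq:stable} with $c_*=1/2$.

Let $h^0\in\mathcal S$ and let $d=|h-h^0|$ be small. Write $F=F_i(h^0)$, $\theta=\theta_{h^0}$, $Y=Y_{h-h^0}$, and let $M=I+DY$ be the differential of $T_h$ on $n_i^\perp$. Put $e(y,\eta)=\varphi_i(\eta)-\theta(y)\cdot\eta$. For a small fixed $r$, let $V(y)$ be the space orthogonal to all $n_j$ with $\dist(y,F_j(h^0))<r$. It contains the range of $DY(y)$. Moreover $\theta(y)+z\in W_i$ for $z\in V(y)$ with $|z|\le c$. Hence $|DY^T\eta|\le Cd\,e(y,\eta)$, and so
\[
e\big(y,(\operatorname{cof}M)\eta\big)\ge(1-Cd)\,e(y,\eta).
\]
Let $\tilde\theta=\theta\circ T_h^{-1}$. The functions $f=\mu_{h^0}-\div\theta$ and $\tilde f=\big((\mu_h-\div\tilde\theta)\circ T_h\big)\det M$ have zero mean on $F$, and $\|f-\tilde f\|_\infty\le Cd$ by Lemma~\ref{lem:mu}. Applying \eqref{eq:excess} to $\tilde\theta$ and to $\theta$, we get
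\[
P_i(T_hA)-\int_{T_hA}\mu_h\ge(1-Cd)\Big(P_i(A)-\int_A\mu_{h^0}\Big)+\int_A\big((1-Cd)f-\tilde f\big).
\]
The last integrand has zero mean and is $O(d)$, so its integral is $O(d)\min\{|A|,|F\setminus A|\}$. Thus $h\in\mathcal S$.
\end{proof}

The next lemma expresses what stability says along the edges.

\begin{lemma}\label{lem:edge}
If $h^0\in\mathcal S$, there is a flat calibration $\xi^0$ such that $\div\xi^0\le\mu_{h^0}-c_*/2$ on all closed edges of $K_{h^0}$.
\end{lemma}

\begin{proof}
Consider an edge $\{y_0+t\tau:0\le t\le\ell\}$ with $|\tau|=1$, and the corresponding edge $\{w_0+t\tau:0\le t\le\ell_W\}$ of $W$. Set $g(t)=\mu_{h^0}(y_0+t\tau)-c_*$. We claim that, for $0<a<b<\ell$,
\begin{equation}\label{eq:strips}
\int_a^bg\ge-\ell_W,\qquad\int_0^bg\ge0,\qquad\int_a^\ell g\ge0,\qquad\int_0^\ell g\ge\ell_W .
\end{equation}
Let $F_i$ contain the edge. Let $\eta_0$ be the outer normal of $F_i$ along it, and let $\eta_-,\eta_+$ be the normals of the adjacent sides at $t=0$ and $t=\ell$. We may compute $P_i$ with the integrand $\varphi_i(\eta)-w_0\cdot\eta$, which vanishes at $\eta_-$ and $\eta_0$ and equals $\ell_W\,\tau\cdot\eta_+$ at $\eta_+$.

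Remove from $F_i$ a strip of depth $d$ along $[a,b]$, whose short sides give the remaining set the outer normals $\eta_+$ at $a$ and $\eta_-$ at $b$. This increases $P_i$ by $\ell_Wd$. If the strip extends to one end of the edge, the change is $0$, and if it extends to both ends, the change is $-\ell_Wd$. Dividing \eqref{eq:stable} by $d$ and letting $d\to0$ proves \eqref{eq:strips}.

By \eqref{eq:strips}, the Lipschitz function
\[
z(t)=\min\Big\{\int_0^tg,\ \ell_W+\min_{0\le a\le t}\int_a^tg\Big\}
\]
takes values in $[0,\ell_W]$, with $z(0)=0$ and $z(\ell)=\ell_W$. Also $z'\le g$, because $z(t)-\int_0^tg$ is nonincreasing. Since $g(0),g(\ell)\ge0$ by \eqref{eq:strips}, this inequality persists when $z$ and $g$ are extended to $\R$ by their endpoint values. Compress the variable slightly towards $\ell/2$ and mollify. We obtain a smooth $\tilde z$ with values in $[0,\ell_W]$, equal to $0$ near $0$ and to $\ell_W$ near $\ell$, such that $\tilde z'\le g+c_*/2$.

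Near the edge put $\xi^0(x)=w_0+\tilde z((x-y_0)\cdot\tau)\,\tau$, so that $\div\xi^0=\tilde z'$. The fields of different edges agree near a common vertex. They thus define a field in a thin neighbourhood of the union of the edges, with values in $W_i$ near $F_i$. We extend it by a convex interpolation with $Y_\gamma$.
\end{proof}

\section{Setting of the problem}\label{sec:set}

\subsection{Weak solutions}
We describe a surface by the joint distribution of position, normal, Cahn--Hoffman vector, potential and gradient of the potential. This is a measure on
\[
Z_\sigma=\big\{(x,\nu,\zeta,\mu,J)\in\R^3\times\Sp\times\R^3\times\overline\R\times\R^3:\ \zeta\in\pa\sigma(\nu),\ J\cdot\nu=0\big\}.
\]
The values $\mu=\pm\infty$ are needed because the energy does not bound the potential on small components. Let $\mathcal T$ be the space of $g\in C^1(\R^3\times\R)$ such that $\nabla_xg$, $\pa_\mu g$ and $\mu g$ extend continuously to $\R^3\times\overline\R$. We write
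\[
\nabla_\nu g=\Pi_\nu\nabla_xg+(\pa_\mu g)J .
\]

\begin{definition}\label{def:weak}
Let $E_0$ have finite perimeter, and let $I=[0,T]$ or $I=[0,\infty)$. A \emph{weak solution} of \eqref{eq:main} with norm $\sigma$ consists of sets $E_t$ with $t\mapsto\chi_{E_t}\in C(I;L^1(\R^3))$ and of a weakly measurable family of finite nonnegative measures $m_t$ on $Z_\sigma$, with the following properties. For a.e.\ $t$,
\begin{equation}\label{W1}
\int\sigma(\nu)\,dm_t\le\En(t):=P_\sigma(E_0)-\int_0^t\!\!\int|J|^2\,dm_s\,ds .
\end{equation}
For every $t$ and every $f\in C^1_c(\R^3)$,
\begin{equation}\label{W2}
\int_{E_t}f-\int_{E_0}f=-\int_0^t\!\!\int J\cdot\nabla f\,dm_s\,ds .
\end{equation}
For a.e.\ $t$, the pair $(E,m)=(E_t,m_t)$ satisfies, for all $X\in C^1_c(\R^3;\R^3)$ and $g\in\mathcal T$,
\begin{gather}
\int X\cdot\nu\,dm=\int_E\div X,\label{W3}\\
\int\big(g\,\nu\cdot\curl X+\nabla_\nu g\cdot(X\times\nu)\big)\,dm=0,\label{W4}\\
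\int\Big(g\big(\sigma(\nu)\div X-\nu\cdot DX\zeta\big)+\nabla_\nu g\cdot\big(\sigma(\nu)X-(X\cdot\nu)\zeta\big)\Big)dm=\int\mu g\,X\cdot\nu\,dm .\label{W5}
\end{gather}
\end{definition}

Condition \eqref{W4} is Stokes' theorem for the field $gX$, and it says that $J$ is the tangential gradient of $\mu$. Condition \eqref{W5} is the relation $\mu=\div\zeta$, tested with $gX$ as in \eqref{eq:firstvar}. In particular, for smooth $\sigma$ every compact embedded classical solution is a weak solution. No rectifiability of $m_t$ is required.

By approximation, \eqref{W3} holds for bounded Lipschitz fields. It implies \eqref{W4} for $g=1$, and also $P_\sigma(E)\le\int\sigma(\nu)\,dm$. Thus $P_\sigma(E_t)\le\En(t)$ for every $t$, by lower semicontinuity.

\subsection{The scheme and flat solutions}
Assume for the moment that $\sigma\in C^1(\R^3\setminus\{0\})$. Let $\|\cdot\|$ be the norm of $H^{-3}(\R^3)$, and recall that $H^3(\R^3)$ embeds into $C^1_b(\R^3)$. For $\vartheta>0$ and $u\in H^{-3}$ define
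\begin{equation}\label{eq:moreau}
\mathcal G(u)=\min_E\Big\{P_\sigma(E)+\frac1{2\vartheta}\|u-\chi_E\|^2\Big\}.
\end{equation}
The minimum is attained. Indeed, a minimizing sequence has bounded perimeter and hence bounded volume, so a subsequence converges in $L^1_{\rm loc}$ and weakly in $L^2$.

Let $\tau=\vartheta^2$ and $u^0=\chi_{E_0}$. Given $u^k$, choose a minimizer $E^k$ in \eqref{eq:moreau}, let $\mu^k\in H^3$ be the Riesz representative of $(u^k-\chi_{E^k})/\vartheta$, and set
\[
\ell^k(f)=\int_{\pa^*E^k}\Pi_\nu\nabla\mu^k\cdot\nabla f\,d\Ha^2,\qquad u^{k+1}=u^k-\tau\ell^k .
\]
The \emph{discrete flow} equals $E^k$ for $t\in[k\tau,(k+1)\tau)$.

\begin{definition}
A \emph{flat solution} for an arbitrary norm $\sigma$ is a limit, in $L^1_{\rm loc}$ for every $t$, of discrete flows with $\vartheta_n\to0$ and with $C^1$ norms $\sigma_n\to\sigma$.
\end{definition}

\begin{theorem}\label{thm:exist}
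Let $\sigma$ be any norm and $E_0$ any set of finite perimeter.
\begin{itemize}
\item[(i)] Flat solutions starting from $E_0$ exist, and each of them is a weak solution on $[0,\infty)$ for suitable measures $m_t$. Weak solutions preserve the volume.
\item[(ii)] Let $E^n_t$ be weak solutions on $I$ with norms $\sigma_n\to\sigma$, such that $|E^n_0\Delta E_0|\to0$ and $P_{\sigma_n}(E^n_0)\to P_\sigma(E_0)$. Then a subsequence converges in $L^1$, for every $t$, to a weak solution with norm $\sigma$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: discrete estimates.} For $t\in[k\tau,(k+1)\tau)$ let $m_t$ be the image of the area measure of $\pa^*E^k$ under $x\mapsto(x,\nu,\nabla\sigma(\nu),\mu^k,\Pi_\nu\nabla\mu^k)$. By minimality, for every $E$,
\[
P_\sigma(E^k)-\int_{E^k}\mu^k\le P_\sigma(E)-\int_E\mu^k+\frac C\vartheta|E\Delta E^k|^2 .
\]
Hence the first variation \eqref{eq:firstvar} of $E^k$ equals $\int_{\pa^*E^k}\mu^kX\cdot\nu$ for every $X\in C^1_c$. We apply this identity, and Stokes' theorem, to the $C^1_c$ field $g(x,\mu^k(x))X(x)$. It follows that $(E^k,m_t)$ satisfies \eqref{W3}--\eqref{W5} exactly.

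By the Cauchy--Schwarz inequality, $\|\ell^k\|^2\le CP_\sigma(E^k)\,\ell^k(\mu^k)$. Using $E^k$ as a competitor for $u^{k+1}$, we find by induction, for small $\vartheta$,
\[
\mathcal G(u^{k+1})\le\mathcal G(u^k)-\tau\ell^k(\mu^k)+\frac{\tau^2}{2\vartheta}\|\ell^k\|^2\le\mathcal G(u^k)-(1-C\vartheta)\,\tau\ell^k(\mu^k),
\]
where $C$ depends on $P_\sigma(E_0)$. Since $\ell^k(\mu^k)=\int|J|^2dm_{k\tau}$, this gives
\begin{equation}\label{eq:discen}
P_\sigma(E^k)+\frac1{2\vartheta}\|u^k-\chi_{E^k}\|^2+(1-C\vartheta)\int_0^{k\tau}\!\!\int|J|^2\,dm_s\,ds\le P_\sigma(E_0).
\end{equation}
The piecewise affine interpolation $u(t)$ of the $u^k$ satisfies \eqref{W2} with $u(t)$ in place of $\chi_{E_t}$ and with smooth $f$. By \eqref{eq:discen} it is uniformly $\frac12$-H\"older continuous in $H^{-3}$, and it lies within $C\sqrt\vartheta$ of the discrete flow.

\emph{Step 2: passage to the limit.} Take $\vartheta_n\to0$ and $\sigma_n\to\sigma$. By Step 1 and compactness in $BV$, a subsequence of the discrete flows converges in $L^1_{\rm loc}$, for every $t$, to sets $E_t$. Along a further subsequence, $m^n_t\,dt$ converges locally weakly$^*$. As the masses of $m^n_t$ are bounded, the limit has the form $m_t\,dt$, and it is concentrated on $Z_\sigma$.

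The integrands in \eqref{W2}--\eqref{W5} are continuous, compactly supported in $x$ and of at most linear growth in $J$, whereas $\iint|J|^2dm^n_t\,dt$ is bounded. These identities therefore pass to the limit after integration in time. Using a countable dense family of test functions, we obtain \eqref{W3}--\eqref{W5} for a.e.\ $t$. Inequality \eqref{W1} follows from \eqref{eq:discen} by lower semicontinuity, after averaging over short time intervals.

Testing \eqref{W2} with cutoffs $f(x/R)$ and letting $R\to\infty$ gives $|E_t|=|E_0|$. By \eqref{W2} and the perimeter bound, $\chi_{E_t}$ is continuous in $L^1_{\rm loc}$. It is continuous in $L^1$ because the volume is constant. This proves (i). Step 2 applied to $(E^n_t,m^n_t)$ proves (ii), where the convergence is in $L^1$ because the volumes converge.
\end{proof}

\section{A minimality property of stable polyhedra}\label{sec:min}

In this section and the next, time is frozen. We fix $h^0\in\mathcal A$ and place the origin in the interior of $K_{h^0}$. We consider:
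\begin{itemize}
\item a polyhedron $K=K_h$, with boundary $\Sigma$ and facets $F_i$;
\item a number $\eps>0$ and a norm $\sigma$ with $|\sigma-\varphi|\le\eps^2$ on $\Sp$;
\item a set $E$ of finite perimeter and a measure $m$ on $Z_\sigma$, with $\int(1+|J|^2)\,dm<\infty$, that satisfy \eqref{W3}--\eqref{W5};
\item a number $\En\ge\int\sigma(\nu)\,dm$.
\end{itemize}
We set
\begin{equation}\label{eq:delta}
\delta=|E\Delta K|+|\En-p(h)|+\eps .
\end{equation}
\emph{All statements of Sections~\ref{sec:min} and~\ref{sec:est} are meant for $|h-h^0|$ and $\delta$ small enough}, depending on $\varphi$, $h^0$ and the auxiliary parameters involved. Constants depend only on $\varphi$, $h^0$ and the parameters shown as subscripts. Note that $m$ has mass at most $C$.

Let
\[
\lambda(x)=\max_i\frac{x\cdot n_i}{h_i},\qquad\pi(x)=\frac x{\lambda(x)}\in\Sigma ,
\]
and let $\Gamma_i$ be the open cone over the relative interior of $F_i$. Fix a radial function $\omega\in C^\infty_c(\R^3\setminus\{0\};[0,1])$, independent of $h$, that equals $1$ near $\{\frac12\le\lambda\le2\}$ and is radially nondecreasing in $K$. We extend the potential by
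\[
\psi=\psi_h=\omega\,\big(\rho_\eps*(\mu_h\circ\pi)\big).
\]
Lemma~\ref{lem:mu} gives, uniformly in $\eps$,
\begin{equation}\label{eq:psi}
\|\psi\|_{C^1}\le C,\qquad\|\psi-\omega\,\mu_h\circ\pi\|_\infty\le C\eps,\qquad\|\psi_h-\psi_{h'}\|_\infty\le C|h-h'| .
\end{equation}
We also set $j(x,\nu)=\omega(x)\,x\cdot\nu/|x|^3$.

\begin{lemma}\label{lem:cal}
The following estimates hold.
\begin{itemize}
\item[(a)] $\int(\varphi(\nu)-\xi\cdot\nu)\,dm\le C_\xi\delta$ for every Lipschitz $\xi:\R^3\to W$ with $\xi(F_i)\subset W_i$ for all $i$. The integrand is nonnegative.
\item[(b)] $m\{\dist(x,\Sigma)\ge r\}\le C_r\delta$ for $r>0$.
\item[(c)] $\int|DY^T\nu|\,dm\le C_Y\delta$ for every flat field $Y$.
\item[(d)] $\int\big((c-j)_++(c-\omega\,x\cdot\nu)_+\big)\,dm\le C\delta$ for some $c>0$.
\item[(e)] $\int_{\{x\cdot n_i\ge(1-s)h_i\}}|\nu-n_i|\,dm\le C(\delta+s)$ for $s\in(0,1]$.
\end{itemize}
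They also hold with $m$ replaced by the area measure of $\pa^*E$ and $\nu$ by $\nu_E$.
\end{lemma}

\begin{proof}
We only use \eqref{W3} and the bound by $\En$, which explains the last sentence. For (a), we have $\int\varphi(\nu)\,dm\le p(h)+C\delta$ and
\[
\int\xi\cdot\nu\,dm=p(h)+\int(\chi_E-\chi_K)\div\xi .
\]

Now take $\xi=(1-2|\lambda-1|)_+\,\theta_h\circ\pi$. Then $\xi\cdot n_i=\gamma_i$ only on $F_i$, so $\xi\cdot n_i\le\gamma_i-c_r$ wherever $\dist(x,F_i)\ge r$. Let $\mathcal N_r(x)$ be the convex cone generated by the $n_i$ with $\dist(x,F_i)<r$; it is $\{0\}$ if there are none. If $|z|\le1$ and $z$ lies in the polar cone of $\mathcal N_r(x)$, then $\xi(x)+c_rz\in W$. Maximizing $z\cdot\nu$ gives $\varphi(\nu)-\xi\cdot\nu\ge c_r\dist(\nu,\mathcal N_r(x))$. By (a),
\[
\int\dist(\nu,\mathcal N_r(x))\,dm\le C_r\delta .
\]
This implies (b). If $r$ is small, then $DY(x)^T$ vanishes on $\mathcal N_r(x)$, and $x\cdot n\ge c|n|$ for $n\in\mathcal N_r(x)$. This gives (c) and (d).

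For (e), note that $\varphi(\nu)-z_i\cdot\nu\ge c|\nu-n_i|$ on $\Sp$. Let $f:\R\to[0,1]$ be smooth and nondecreasing, with $f=0$ below $1-2s$ and $f=1$ above $1-s$, and evaluate it at $x\cdot n_i/h_i$. Since $(\xi-z_i)\cdot n_i\le0$, we have $\div(f(\xi-z_i))\le f\div\xi$. Therefore
\[
\int f\,(\varphi(\nu)-z_i\cdot\nu)\,dm\le\int(\varphi(\nu)-\xi\cdot\nu)\,dm+\int_Ef\div\xi\le C(\delta+s).\qedhere
\]
\end{proof}

Our relative energy is
\begin{equation}\label{eq:X}
\Ex=\En-p(h)-\int(\chi_E-\chi_K)\psi\,dx+\eps .
\end{equation}
It controls $\delta$ linearly, provided $K$ is, up to a constant, a best polyhedral approximation of $E$.

\begin{proposition}\label{prop:coer}
Let $h^0\in\mathcal S$ and $\Lambda\ge1$, and assume that
\begin{equation}\label{eq:bestfit}
|E\Delta K_h|\le\Lambda|E\Delta K_{h'}|\qquad\text{whenever }|h'-h|\le1/\Lambda .
\end{equation}
Then $c_\Lambda\delta\le\Ex\le C\delta$.
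\end{proposition}

\begin{proof}
The upper bound is clear. Fix $r\in(0,\frac12)$ and let $S=\{|\lambda-1|<r\}$. By Lemma~\ref{lem:cal}(b) and the relative isoperimetric inequality in the two components of $\R^3\setminus\overline S$,
\begin{equation}\label{eq:far}
|(E\Delta K)\setminus S|\le C_r\delta^{3/2}.
\end{equation}
Put $\mathrm{err}=r\delta+C_r\delta^{3/2}$. For $|l-1|<r$ define
\[
A_{i,l}=\{y\in F_i:ly\in E\},\qquad a_i(l)=\frac{|A_{i,l}|}{|F_i|},\qquad\mathcal M=\sum_i\int_{1-r}^{1+r}\min\{a_i,1-a_i\}\,dl .
\]

\emph{Step 1: $c\mathcal M\le\Ex-\eps+C\,\mathrm{err}$.} Let $\xi=\omega\,\theta_h\circ\pi$. In $\Gamma_i\cap S$ we have $\xi\in W_i$ and $\div\xi=\lambda^{-1}(\div\theta_h)\circ\pi$. There we also have $\varphi(\nu)-\xi\cdot\nu\ge\varphi_i(\Pi_{n_i}\nu)-\xi\cdot\Pi_{n_i}\nu$. We slice by planes parallel to $F_i$, and use \eqref{eq:excess} and \eqref{eq:stable}, whose constant is locally uniform by the proof of Lemma~\ref{lem:open}. This gives
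\begin{align*}
\int_{\pa^*E\cap S}(\varphi(\nu_E)-\xi\cdot\nu_E)\,d\Ha^2&\ge\sum_ih_i\int_{1-r}^{1+r}l\Big(P_i(A_{i,l})-\int_{A_{i,l}}\div\theta_h\Big)dl\\
&\ge c\mathcal M+\int_S\chi_E\Big(\frac{\mu_h\circ\pi}\lambda-\div\xi\Big)dx .
\end{align*}
The last bracket has zero mean on each slice $lF_i$, so $\chi_E$ may be replaced by $\chi_E-\chi_K$. On the other hand,
\[
P_\varphi(E)-p(h)=\int_{\pa^*E}(\varphi(\nu_E)-\xi\cdot\nu_E)\,d\Ha^2+\int(\chi_E-\chi_K)\div\xi\,dx .
\]
The claim follows from \eqref{eq:far}, from $\En\ge P_\varphi(E)-C\eps^2$, and from the bound $|\lambda^{-1}\mu_h\circ\pi-\psi|\le C(r+\eps)$ in $S$.

\emph{Step 2: $|E\Delta K|\le C\Lambda(\mathcal M+\mathrm{err})$.} Slicing along rays and using Lemma~\ref{lem:cal}(d), we get, for $l<l'$ outside a null set,
\[
a_i(l')-a_i(l)\le C\int_{\pa^*E\cap S}(x\cdot\nu_E)_-\,d\Ha^2\le C\delta\le\tfrac14 .
\]
Let $l_i$ be the essential supremum of $\{a_i\ge\frac12\}$, or $1-r$ if this set is null. Then $a_i<\frac12$ above $l_i$ and $a_i\ge\frac14$ below $l_i$. Hence
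\[
|a_i-\chi_{\{l<l_i\}}|\le3\min\{a_i,1-a_i\}\le3|a_i-\chi_{\{l<1\}}| .
\]
The outer inequality gives $|l_i-1|\le C\delta$. The first one, with \eqref{eq:far}, shows that $E$ differs from $\bigcup_i(\Gamma_i\cap\{\lambda<l_i\})$ by a volume of at most $C(\mathcal M+\mathrm{err})$. If $h'_i=l_ih_i$, this union agrees a.e.\ with $K_{h'}$ outside a $C\delta$-neighbourhood of the edges, whose volume is $O(\delta^2)$. The claim follows from \eqref{eq:bestfit}.

\emph{Step 3.} By Step 1, $|\Ex-\eps|\le\Ex-\eps+C\,\mathrm{err}$. Also $|\En-p(h)|\le|\Ex-\eps|+C|E\Delta K|$. Together with Steps 1 and 2 this yields $\delta\le C_\Lambda(\Ex+C\,\mathrm{err})$. We absorb the last term by taking first $r$ and then $\delta$ small.
\end{proof}

\section{Preliminary estimates}\label{sec:est}

We keep the setting of Section~\ref{sec:min} and define
\[
w=\mu-\psi(x),\qquad\nabla_\nu w=J-\Pi_\nu\nabla\psi,\qquad D=\int|\nabla_\nu w|^2\,dm .
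\]
Let $C_1=1+4/\min_ih^0_i$. For $C_1\eps\le s\le\frac14$ we set
\[
R_s=\delta+s+m\{\lambda<1-s\}.
\]
We first bound all errors in terms of $R_s$ and $D$. Stability is used only in Proposition~\ref{prop:area}, to estimate $R_s$ itself.

Define the disjoint sets
\[
G_i=\{x:\ x\cdot n_i\ge(1-s)h_i,\ \ x\cdot n_k<(1-2s)h_k\text{ for all }k\ne i\}.
\]
If $x\in G_i$, then $B_\eps(x)\subset\Gamma_i$. Let $e_s(x,\nu)=\min\{1,|\nu-n_i|+|\lambda(x)-1|\}$ for $x\in G_i$, and let $e_s=1$ if $x$ lies in no $G_i$.

\begin{lemma}\label{lem:A}
We have $\int e_s\,dm\le CR_s$. Moreover, there is $A\in C^\infty_c(\R^3;\R^3)$ such that, with $Y=Y_{v(h)}$,
\begin{equation}\label{eq:A}
|A\times\nu-\Pi_\nu\nabla\psi|+|\nu\cdot\curl A-\nu\cdot Y|\le C(e_s+\eps)\qquad\text{on }\R^3\times\Sp .
\end{equation}
\end{lemma}

\begin{proof}
If $x$ lies in no $G_i$, then either $\lambda(x)<1-s$, or $x\cdot n_i\ge(1-2s)h_i$ for two different indices. Since $\nu$ cannot be close to two different normals, the second set has measure at most $C(\delta+s)$ by Lemma~\ref{lem:cal}(e). The same lemma bounds $\int_{G_i}|\nu-n_i|\,dm$. On $G_i$ we have $(1-\lambda)_+\le s$. Finally, $f=\min\{1,(\lambda-1)_+\}$ vanishes on $K$, so Lemma~\ref{lem:cal}(a) gives
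\[
\int f\varphi(\nu)\,dm\le C\delta+\int_E\div(fY_\gamma)\le C\delta .
\]
This proves the first assertion.

In $\Gamma_i$ let $A^0=(D\pi)^T(n_i\times\nabla\mu_h)\circ\pi$. This field represents the pull-back under $\pi$ of the conjugate differential of $\mu_h$. On planes parallel to $F_i$ the map $\pi$ is a homothety, so
\begin{equation}\label{eq:A0}
A^0\times n_i=\Pi_{n_i}\nabla(\mu_h\circ\pi),\qquad\curl A^0=\frac{v_i(h)\,x}{h_i\lambda^3}\qquad\text{in }\Gamma_i .
\end{equation}
The field $A^0$ is locally bounded in $\R^3\setminus\{0\}$. Its tangential traces agree on the common boundary of two cones, because $A^0\cdot x=0$ and $\mu_h$ is $C^1$ across an unfolded edge. Hence $\curl A^0$ has no singular part in $\R^3\setminus\{0\}$.

Set $A=\omega\,(\rho_\eps*A^0)$. Then $|A|+|\curl A|\le C$, so it is enough to check \eqref{eq:A} where $e_s<\frac12$. There $B_\eps(x)\subset\Gamma_i$ for some $i$, and $\omega=1$ near $x$. The first identity in \eqref{eq:A0} is linear with constant coefficients, so it survives the mollification. The second one gives $\nu\cdot\curl A=v_i(h)+O(e_s+\eps)$, and likewise $\nu\cdot Y=v_i(h)+O(e_s)$.
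\end{proof}

\subsection{Estimate of the potential}
No Poincar\'e inequality is available on $m$, so we project onto the sphere. For $O\subset\Sp$ let $\Gamma(O)=\{x\neq0:x/|x|\in O\}$. If $g\in\mathcal T+\R$, let $\widehat g$ be the image of the signed measure $g\,j\,m$ under $x\mapsto x/|x|$.

\begin{lemma}\label{lem:push}
The measure $\widehat g$ is a function in $BV(\Sp)$, and for every open $O$
\begin{equation}\label{eq:BV}
|D\widehat g|(O)\le C\int_{\Gamma(O)}|\nabla_\nu(\omega g)|\,dm .
\end{equation}
If $0\le g\le1$, then for every Borel set $O$
\begin{equation}\label{eq:equiv}
c\int_O|\widehat g|\le\int_{\Gamma(O)}g\,dm\le C\int_O|\widehat g|+C\delta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha$ be a smooth $1$-form with compact support in $O$, and let $X$ represent its pull-back under $x\mapsto x/|x|$. Then $|X|\le\|\alpha\|_\infty/|x|$ and $\curl X=(*d\alpha)(x/|x|)\,x/|x|^3$. By \eqref{W4}, applied to $\omega g$,
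\[
\Big|\int_{\Sp}*d\alpha\ d\widehat g\Big|\le C\|\alpha\|_\infty\int_{\Gamma(O)}|\nabla_\nu(\omega g)|\,dm .
\]
This proves \eqref{eq:BV}. Estimate \eqref{eq:equiv} follows from $|j|\le C$ and Lemma~\ref{lem:cal}(d).
\end{proof}

\begin{lemma}\label{lem:pot}
For every $a>0$ and every Borel set $O\subset\Sp$,
\begin{align}
m\{|w|\ge a\}&\le C\big(\delta+a^{-1}R_s+a^{-4}D\big),\label{eq:P1}\\
m\{|w|\ge a,\ x\in\Gamma(O)\}&\le C\delta+C_a|O|^{1/2}(R_s+D).\label{eq:P2}
\end{align}
\end{lemma}

\begin{proof}
Let $q=w^2/(a^2+w^2)$ and $g=w^3/(a^2+w^2)^2$. Then $g$ and $q^2-1$ belong to $\mathcal T$, and
\[
wg=q^2,\qquad|g|\le a^{-1},\qquad|\nabla_\nu g|\le3a^{-2}q|\nabla_\nu w| .
\]
By Lemma~\ref{lem:cal}(b),
\[
\mathcal I:=\int|\nabla_\nu(\omega g)|\,dm\le3a^{-2}\Big(D\int q^2dm\Big)^{1/2}+Ca^{-1}\delta .
\]
We use \eqref{W5} with the function $\omega g$ and with $X=x$ near the support of $\omega$. Since $\nu\cdot\zeta=\sigma(\nu)$,
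\begin{equation}\label{eq:dil}
\int q^2\omega\,x\cdot\nu\,dm=\int\omega g\,\big(2\sigma(\nu)-\psi\,x\cdot\nu\big)\,dm+O(\mathcal I).
\end{equation}
Define a bounded function $b$ on $\Sp$ by $b(y/|y|)\,h_i/|y|^3=2\gamma_i-h_i\mu_h(y)$ for $y\in F_i$. By \eqref{eq:dp} and \eqref{eq:constr},
\[
\int_{\Sp}b=2p(h)-\sum_ih_iP_i(F_i)=0 .
\]
Moreover $\omega\,(2\sigma(\nu)-\psi\,x\cdot\nu)=b(x/|x|)\,j+O(e_s+\eps)$. Hence the integral on the right of \eqref{eq:dil} equals $\int_{\Sp}b\,\widehat g+O(R_s/a)$. By the Poincar\'e inequality on $\Sp$ and \eqref{eq:BV}, $|\int b\,\widehat g|\le C\mathcal I$. Lemma~\ref{lem:cal}(d) and Young's inequality now give
\[
\int q^2dm\le C\big(\delta+a^{-1}R_s+a^{-4}D\big).
\]
This proves \eqref{eq:P1}, because $q\ge\frac12$ where $|w|\ge a$.

Since $|\nabla_\nu q^2|\le C_aq|\nabla_\nu w|$, Lemma~\ref{lem:push} shows that $\widehat{q^2}$ has $BV$ norm at most $C_a(R_s+D)$. The same bound holds for its $L^2$ norm, and \eqref{eq:P2} follows from \eqref{eq:equiv}.
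\end{proof}

\subsection{Estimate of the area inside the polyhedron}
The next proposition is the key estimate. It is not a consequence of energy bounds: if an edge of $K$ is cut off at depth $d$, then $\delta-\eps$ is of order $d^2$, while the area inside $K$ is of order $d$.

\begin{proposition}\label{prop:area}
Let $h^0\in\mathcal S$. For every $\alpha\in(0,1)$ there is $L=L_\alpha\ge C_1$ such that
\[
R_{4L\delta}\le C_\alpha\delta+\alpha D .
\]
\end{proposition}

\begin{proof}
We shall choose $M$ large, then $r$ small, then $L$ large. Put $s=L\delta$ and $Q=R_{4s}+D$. Lemma~\ref{lem:pot} will be applied with $4s$ in place of $s$.

\emph{Step 1: the test functions.} Let $F_i^r$ be the set of points of $F_i(h^0)$ at distance greater than $r$ from its boundary, and let $O_i\subset\Sp$ be its radial projection. The set $O_0=\Sp\setminus\bigcup_{i\ge1}O_i$ has area at most $Cr$. Choose $\beta_i\in C^\infty_c(\R^3;[0,1])$ with disjoint supports, equal to $1$ near $\overline{F^r_i}$ and to $0$ near the other facets. With $\xi^0$ from Lemma~\ref{lem:edge}, set
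\[
\xi=\xi^0+\kappa\sum_i\beta_i(z_i-\xi^0),
\]
where $\kappa=\kappa_r\in(0,1)$ is so small that $|\div\xi-\div\xi^0|\le a:=c_*/8$. Then $\xi$ is a flat calibration, and $|\div\xi|\le C$ independently of $r$. By Lemma~\ref{lem:edge} and \eqref{eq:psi}, for small $r$,
\begin{equation}\label{eq:gap}
\psi-\div\xi\ge2a\qquad\text{in }\Gamma(O_0)\cap\{\dist(x,\Sigma)<r\}.
\end{equation}
Near $\overline{F^r_i}$, the field $\xi$ stays in a compact subset of the relative interior of $W_i$. Since $\varphi$ is even, $\varphi(\nu)\ge|z\cdot\nu|$ for all $z\in W$. Therefore $\varphi(\nu)\geq|\xi\cdot\nu|$ everywhere, and
\begin{equation}\label{eq:strict}
\varphi(\nu)-|\xi\cdot\nu|\ge c_r|\Pi_\nu n_i|\qquad\text{for $x$ near }\overline{F_i^r}.
\end{equation}

Let $\lambda_\eps=\rho_\eps*\lambda$, so that $\lambda\le\lambda_\eps\le\lambda+s$. Let $f$ be smooth and nonincreasing, with $f=1$ below $1-3s$, $f=0$ above $1-2s$ and $|f'|\le2/s$. Let $g\in C^\infty_c((-2M,2M);[0,1])$ equal $1$ on $[-M,M]$, with $|g'|\le2/M$. Define
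\[
u(x,\mu)=f(\lambda_\eps(x))\,g(\mu),\qquad\mathcal U=\int u\,dm,\qquad\mathcal B=\int g(\mu)\,|f'(\lambda_\eps)|\,\big(\varphi(\nu)-|\xi\cdot\nu|\big)\,dm .
\]
Both quantities are finite and nonnegative. For large $M$, estimate \eqref{eq:P1} and $|J|\le C+|\nabla_\nu w|^2$ give
\begin{equation}\label{eq:largemu}
m\{|\mu|\ge M\}+\int|g'(\mu)||J|\,dm\le C(\delta+Q/M).
\end{equation}

\emph{Step 2: the region near the edges.} We apply \eqref{W5} to the function $u$ and the field $\xi$. On the support of $f'(\lambda_\eps)$, the vector $\nabla\lambda_\eps$ is a convex combination of vectors $n_i/h_i$ with $\dist(x,F_i)\le Cs$. For these indices $\xi\cdot n_i=\gamma_i$, while $|\zeta\cdot n_i|\le\sigma(n_i)\le\gamma_i+\eps^2$. Thus
\[
\nabla\lambda_\eps\cdot\big(\sigma(\nu)\xi-(\xi\cdot\nu)\zeta\big)\ge c\big(\varphi(\nu)-|\xi\cdot\nu|\big)-C\eps^2 .
\]
The vector in brackets is orthogonal to $\nu$, and $f'\le0$. So the term of \eqref{W5} that contains $f'$ is at most $-c\mathcal B+C\eps^2/s\le-c\mathcal B+C\delta$. The term containing $g'$ is bounded by \eqref{eq:largemu}, and the term $u\,\nu\cdot D\xi\,\zeta$ by Lemma~\ref{lem:cal}(c). By Lemma~\ref{lem:cal}(a) we may replace $\xi\cdot\nu$ by $\varphi(\nu)$ on the right of \eqref{W5}. We obtain
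\[
c\mathcal B+\int u\,(\mu-\div\xi)\,\varphi(\nu)\,dm\le C_{M,r}\delta+CQ/M .
\]
Now $|\mu-\div\xi|\le CM$ on the support of $u$. In the region of \eqref{eq:gap} we have $\mu-\div\xi\ge a$ unless $|w|\ge a$. Lemma~\ref{lem:cal}(b) and \eqref{eq:P2} with $O=O_0$ therefore give
\begin{equation}\label{eq:step2}
\mathcal B+\mathcal U\le C_{M,r}\delta+C\big(M^{-1}+Mr^{1/2}\big)Q+CM\sum_{i\ge1}\int_{\Gamma(O_i)}u\,dm .
\end{equation}

\emph{Step 3: the interior of the facets.} Since $|K\setminus E|\le\delta$, there is $s'\in(s,2s)$ such that
\[
B=\{y\in\Sp:(1-s')\pi(y)\notin E\}\qquad\text{satisfies}\qquad|B|\le C\delta/s=C/L .
\]
We may take $s'$ to be a Lebesgue point of the $L^1(\Sp)$-valued map $s'\mapsto\chi_B$. Test \eqref{W3} with $\beta(x/|x|)\,k(\lambda)\,\omega\,x/|x|^3$, where $\beta\ge0$ is smooth and $k$ is a piecewise affine cutoff increasing to $\chi_{(-\infty,1-s')}$. As $\omega$ is radially nondecreasing in $K$, integration along rays gives
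\[
\int_{\{\lambda<1-s'\}}\beta(x/|x|)\,j\,dm\le\int_B\beta .
\]
This is an inequality between measures on $\Sp$, so we may take $\beta=1-\chi_B$. Since $u=0$ on $\{\lambda\ge1-s'\}$, Lemma~\ref{lem:cal}(d) yields $\int_{\Gamma(\Sp\setminus B)}u\,dm\le C\delta$. By \eqref{eq:equiv} and the Sobolev inequality in $O_i$,
\[
\int_{\Gamma(O_i)}u\,dm\le C\delta+C|B|^{1/2}\|\widehat u\|_{L^2(O_i)}\le C\delta+C_rL^{-1/2}\big(|D\widehat u|(O_i)+\mathcal U\big).
\]
Points of $\Gamma(O_i)$ at which $f'(\lambda_\eps)\ne0$ are close to $F_i^r$, and there $\nabla\lambda_\eps=n_i/h_i$. Thus \eqref{eq:BV}, \eqref{eq:strict} and \eqref{eq:largemu} give $|D\widehat u|(O_i)\le C_r\mathcal B+CQ$. Consequently
\begin{equation}\label{eq:step3}
\sum_{i\ge1}\int_{\Gamma(O_i)}u\,dm\le C\delta+C_rL^{-1/2}(\mathcal B+\mathcal U+Q).
\end{equation}

\emph{Step 4: conclusion.} Insert \eqref{eq:step3} in \eqref{eq:step2}. For large $L$ the term $\mathcal B+\mathcal U$ is absorbed. Since $m\{\lambda<1-4s\}\le\mathcal U+m\{|\mu|\ge M\}$, we arrive at
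\[
R_{4s}\le(C_{M,r}+4L)\delta+C\big(M^{-1}+Mr^{1/2}+C_rML^{-1/2}\big)(R_{4s}+D).
\]
Choose $M$, $r$ and $L$, in this order, so that the coefficient of $R_{4s}+D$ is at most $\alpha/2$.
\end{proof}

\subsection{Estimate of the dissipation}

\begin{proposition}\label{prop:diss}
For $C_1\eps\le s\le\frac14$ and $f\in C^\infty_c(\R^3)$,
\begin{gather}
\int J\cdot(J-\nabla\psi)\,dm\ge\tfrac34D-CR_s,\label{eq:diss}\\
\Big|\int J\cdot\nabla f\,dm+\sum_iv_i(h)\int_{F_i}f\,d\Ha^2\Big|\le C\|f\|_{C^1}(D+R_s)^{1/2}.\label{eq:vel}
\end{gather}
\end{proposition}

\begin{proof}
The left-hand side of \eqref{eq:diss} equals $D+\int\nabla_\nu w\cdot\nabla\psi\,dm$, and we estimate the last integral. Let $A$ and $Y$ be as in Lemma~\ref{lem:A}. For $M\ge1$ let $g$ be the cutoff of the previous proof, now evaluated at $w$. Put
\[
\mathcal R=\int_{\{|w|\ge M\}}(1+|\nabla_\nu w|)\,dm .
\]
The derivative of $w\mapsto wg(w)$ is bounded independently of $M$, and it equals $1$ on $[-M,M]$. By \eqref{eq:A}, and by \eqref{W4} applied to $wg$ and $A$,
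\[
\int\nabla_\nu w\cdot\nabla\psi\,dm=-\int wg\,Y\cdot\nu\,dm+O\big((DR_s)^{1/2}+MR_s+\mathcal R\big).
\]
Next apply \eqref{W5} to $g$ and $Y$. With Lemma~\ref{lem:cal}(a),(c) and then \eqref{W3}, we get
\begin{align*}
\int wg\,Y\cdot\nu\,dm&=\int\big((\div Y)\,Y_\gamma-\psi Y\big)\cdot\nu\,dm+O(\delta+\mathcal R)\\
&=\sum_i\int_{F_i}\big(\gamma_i\div Y-v_i(h)\,\mu_h\big)\,d\Ha^2+O(\delta+\mathcal R).
\end{align*}
The sum vanishes by \eqref{eq:divY} and \eqref{eq:constr}. By \eqref{eq:P1},
\[
\mathcal R\le2M^2\,m\{|w|\ge M\}+M^{-2}D\le CM^2R_s+CM^{-2}D .
\]
Choosing $M$ large and using Young's inequality proves \eqref{eq:diss}.

For \eqref{eq:vel}, we use \eqref{eq:A} and the identity $\int\nu\cdot\curl(fA)\,dm=0$. Up to errors of size $C\|f\|_{C^1}(D^{1/2}+R_s)$, the quantity $-\int J\cdot\nabla f\,dm$ equals, in turn,
\[
-\int(A\times\nu)\cdot\nabla f\,dm=\int f\,\nu\cdot\curl A\,dm,\qquad\int fY\cdot\nu\,dm,\qquad\sum_iv_i(h)\int_{F_i}f\,d\Ha^2 .
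\]
Since $R_s\le C$, the proof is complete.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{theorem}\label{thm:main}
Let $\varphi$ be a norm on $\R^3$ whose Wulff shape is a simple polytope. Let $h^*:[0,T]\to\mathcal S$ be a polyhedral flow, and write $K_t=K_{h^*(t)}$. There are $\delta_*,C>0$ with the following property. Let $\sigma$ be any norm, let $(E_t,m_t)$ be a weak solution with norm $\sigma$ on $[0,T']$, where $T'\le T$, and assume that
\[
\delta_0:=|E_0\Delta K_0|+|P_\sigma(E_0)-P_\varphi(K_0)|+\|\sigma-\varphi\|_{L^\infty(\Sp)}^{1/2}<\delta_* .
\]
Then
\begin{equation}\label{eq:stab}
|E_t\Delta K_t|+|P_\sigma(E_t)-P_\varphi(K_t)|\le C\delta_0^{1/2}\qquad\text{for all }t\in[0,T'].
\end{equation}
In particular, if $\sigma=\varphi$ and $E_0=K_0$, then $E_t=K_t$ for all $t$. In this case, for a.e.\ $t$, the spatial marginal of $m_t$ is the area measure of $\pa K_t$, and $\nu=\nu_{K_t}(x)$ and $\mu=\mu_{h^*(t)}(x)$ hold $m_t$-a.e.
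\end{theorem}

\begin{proof}
Fix $\eps\in(\delta_0,\delta_*)$. It is enough to prove \eqref{eq:stab} with $\eps$ in place of $\delta_0$. Let $\delta_1>\delta_*$ be a small constant. We work on the largest interval $[0,T_1]\subset[0,T']$ on which
\begin{equation}\label{eq:boot}
|E_t\Delta K_t|+|\En(t)-P_\varphi(K_t)|\le\delta_1 .
\end{equation}
The left-hand side is continuous in $t$.

\emph{Step 1: choice of the comparison polyhedron.} Let $b_i(t)$ be the barycentre of $F_i(h^*(t))$, and set $f_i(t,x)=\rho_{r_0}(x-b_i(t))$. Here $r_0$ is so small that $B_{2r_0}(b_i(t))$ meets the plane of no other facet. For $h$ near $h^*(t)$, the integral $\int_{K_h}f_i$ depends only on $h_i$, with derivative $\int_{F_i(h)}f_i\ge c$. By \eqref{eq:boot} there is a unique $h(t)$ near $h^*(t)$ such that
\begin{equation}\label{eq:moments}
\int(\chi_{E_t}-\chi_{K_{h(t)}})f_i(t,x)\,dx=0,\qquad i=1,\dots,N .
\end{equation}
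For every $h'$ near $h^*(t)$ we then have $|h(t)-h'|\le C|E_t\Delta K_{h'}|$. This implies \eqref{eq:bestfit} with a fixed $\Lambda$, and also $|h(t)-h^*(t)|\le C\delta_1$. Let $\delta(t)$ be the quantity \eqref{eq:delta} for $E_t$, $\En(t)$ and $h(t)$. Then $\delta(t)\le C\delta_1$ and $\delta(0)+|h(0)-h^*(0)|\le C\eps$.

By \eqref{W2} the curve $h$ is absolutely continuous, and for a.e.\ $t$
\begin{equation}\label{eq:hprime}
h_i'\int_{F_i(h)}f_i\,d\Ha^2=-\int J\cdot\nabla f_i\,dm_t+\int(\chi_{E_t}-\chi_{K_h})\,\pa_tf_i\,dx .
\end{equation}

\emph{Step 2: localization.} For each $h^0\in h^*([0,T])$ we choose an origin inside $K_{h^0}$, and then $\alpha$ so small that Propositions~\ref{prop:area} and~\ref{prop:diss} give
\begin{equation}\label{eq:combined}
\int J\cdot(J-\nabla\psi)\,dm\ge\tfrac12D-C\delta,\qquad R_{4L\delta}\le C(\delta+D).
\end{equation}
These estimates and Proposition~\ref{prop:coer} hold for $h$ in a neighbourhood of $h^0$ and for small $\delta$. By compactness, we can divide $[0,T]$ into finitely many intervals and fix $\delta_1$ so that, on each interval, they apply to $h(t)$ with a single $h^0$. On such an interval, \eqref{eq:hprime} and \eqref{eq:vel} give
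\begin{equation}\label{eq:ode}
|h'-v(h)|\le C(\delta+D)^{1/2}.
\end{equation}

\emph{Step 3: the relative energy inequality.} Let $\Ex(t)$ be given by \eqref{eq:X}, and write $h=h(t)$, $\tilde h=h(\tilde t)$. Then
\begin{align*}
\Ex(\tilde t)-\Ex(t)={}&\En(\tilde t)-\En(t)-\int(\chi_{E_{\tilde t}}-\chi_{E_t})\psi_h-\int(\chi_{E_{\tilde t}}-\chi_{K_{\tilde h}})(\psi_{\tilde h}-\psi_h)\\
&-\Big(p(\tilde h)-p(h)-\int(\chi_{K_{\tilde h}}-\chi_{K_h})\psi_h\Big).
\end{align*}
By \eqref{W2} and \eqref{eq:psi}, $\Ex$ is absolutely continuous. Divide by $\tilde t-t$ and let $\tilde t\to t$. For a.e.\ $t$, identity \eqref{W2} can be differentiated for all $f\in C^1_c$ at once, by separability. The term containing $\psi_{\tilde h}-\psi_h$ contributes at most $C\delta|h'|$. By \eqref{eq:dp} and \eqref{eq:constr}, the last bracket contributes $\sum_ih_i'\int_{F_i}(\mu_h-\psi_h)=O(\eps|h'|)$. Hence, by \eqref{eq:combined} and \eqref{eq:ode},
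\begin{equation}\label{eq:gron}
\Ex'\le-\int J\cdot(J-\nabla\psi)\,dm_t+C\delta|h'|\le-\tfrac14D+C\delta .
\end{equation}

\emph{Step 4: conclusion.} By Proposition~\ref{prop:coer}, $\Ex$ and $\delta$ are comparable for a.e.\ $t$, and hence for all $t$ by continuity. Gr\"onwall's lemma, applied on each of the finitely many intervals, gives
\begin{equation}\label{eq:final}
\sup_{[0,T_1]}\delta+\int_0^{T_1}D\,dt\le C\eps .
\end{equation}
Since $v$ is smooth, \eqref{eq:ode} then implies $|h-h^*|\le C\eps^{1/2}$. So the left-hand side of \eqref{eq:boot} is at most $C\eps^{1/2}$, and $T_1=T'$ if $\delta_*$ is small. Finally
\[
p(h(t))-C\delta(t)\le P_\sigma(E_t)\le\En(t),
\]
where the first inequality follows from $P_\varphi(E_t)\ge\int_{E_t}\div Y_\gamma$. This proves \eqref{eq:stab}.

If $\delta_0=0$, we let $\eps\to0$ and find $E_t=K_t$, $h=h^*$ and $\En(t)=P_\varphi(K_t)$. By Lemma~\ref{lem:cal}(b),(e), the measure $m_t$ is concentrated on $\bigcup_i\{x\in F_i,\ \nu=n_i\}$, and \eqref{W3} identifies its spatial marginal. By \eqref{eq:P1}, \eqref{eq:combined} and \eqref{eq:final}, $\int m_t\{|w|\ge a\}\,dt\le C_a\eps$ for every $a>0$. Since $\psi\to\mu_h$ uniformly on $\Sigma_h$, we conclude that $\mu=\mu_h(x)$ a.e.
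\end{proof}

\section{Consistency of flat flows and facet breaking}\label{sec:cons}

\begin{corollary}\label{cor:cons}
Let $E_0$ be a stable admissible polyhedron, and let $[0,T_e)$ be the maximal interval on which the polyhedral flow $K_t$ starting from $E_0$ exists and is stable.
\begin{itemize}
\item[(i)] We have $T_e>0$, and every flat solution with norm $\varphi$ starting from $E_0$ equals $K_t$ on $[0,T_e)$. In particular, $K_t$ is a weak solution.
\item[(ii)] If $\sigma_n\to\varphi$, $|E_0^n\Delta E_0|\to0$ and $P_{\sigma_n}(E^n_0)\to P_\varphi(E_0)$, then any global weak solutions $E^n_t$ with norms $\sigma_n$ converge to $K_t$ in $L^1$ and in energy, locally uniformly on $[0,T_e)$.
\item[(iii)] Every admissible polyhedron $E_0$ that is sufficiently close to $W$ and has the same volume is stable. For such $E_0$ we have $T_e=\infty$, and $K_t$ converges exponentially to a translate of $W$.
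\end{itemize}
\end{corollary}

\begin{proof}
Parts (i) and (ii) follow from Lemma~\ref{lem:open} and Theorems~\ref{thm:exist} and~\ref{thm:main}.

For (iii), consider the manifold $\mathcal V=\{h\in\mathcal A:|K_h|=|W|\}$. For a tangent vector $k$, let $u_k$ solve $\Delta_{\Sigma_h}u_k=\sum_ik_i\chi_{F_i}$. Then $\int|\nabla u_k|^2$ defines a smooth Riemannian metric on $\mathcal V$, invariant under translations of $K_h$. Since
\[
dp(k)=\int_{\Sigma_h}\mu_h\Delta_{\Sigma_h}u_k=-\int_{\Sigma_h}\nabla\mu_h\cdot\nabla u_k ,
\]
the polyhedral flow is the gradient flow of $p$. The minimizers of $p$ on $\mathcal V$ form the manifold of translates of $W$. By the quantitative Wulff inequality \cite{FMP}, namely
\[
P_\varphi(E)-P_\varphi(W)\ge c\min_x|E\Delta(x+W)|^2\qquad\text{for }|E|=|W|,
\]
the Hessian of $p$ is positive definite transversally to this manifold. Thus $|\operatorname{grad}p|^2\ge c(p-\min p)$ nearby. A trajectory that starts close to $W$ therefore has small length, stays in $\mathcal S$ by Lemma~\ref{lem:open}, and converges exponentially.
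\end{proof}

We now show that the stability condition cannot be dropped.

\begin{theorem}\label{thm:nec}
Let $(E_t,m_t)$ be a weak solution with norm $\varphi$ on $[0,T]$, where $T>0$. Assume that $E_t=K_{h(t)}$ with $h(t)\in\mathcal A$ for all $t$. Then $h$ is a polyhedral flow, and $h(t)$ is semistable for every $t\in[0,T]$.
\end{theorem}

\begin{proof}
The curve $h$ is continuous. Testing \eqref{W2}, locally in time, with fixed bump functions $f_i$ centred on the facets, we see that it is absolutely continuous and satisfies \eqref{eq:hprime}.

In the proof of Theorem~\ref{thm:main}, stability was used only through Propositions~\ref{prop:coer} and~\ref{prop:area}. Their conclusions are now automatic. Indeed, by \eqref{W3} the vector measure $\nu\,m_t$ projects to $-D\chi_{K_h}$, which is concentrated on $\Sigma_h$. Hence
\[
\int_{\{x\in\Sigma_h\}}\varphi(\nu)\,dm_t\ge\int_{\{x\in\Sigma_h\}}Y_\gamma\cdot\nu\,dm_t=p(h).
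\]
It follows that $\En\ge p(h)$, so that $\Ex=\delta$, and that $m_t\{x\notin\Sigma_h\}\le C\delta$, so that $R_{C_1\delta}\le C\delta$. Since $\delta(0)=\eps$, we obtain \eqref{eq:ode}--\eqref{eq:final} as before, for every small $\eps$. Letting $\eps\to0$ shows that $h'=v(h)$ and that $m_t$ has the form described in Theorem~\ref{thm:main}.

Fix a time at which this description and \eqref{W5} hold, and let $f$ be smooth with compact support in the relative interior of $F_i$. Test \eqref{W5} with $X=fn_i$, where $f$ is extended constantly along $n_i$ and cut off away from $F_i$, and with $g=1$ near the range of $\mu_h$. Since $\zeta\in W_i$ on $F_i$,
\[
\int_{F_i}f\mu_h\,d\Ha^2=-\int\nabla f\cdot\zeta\,dm_t\le\int_{F_i}\varphi_i(-\nabla f)\,d\Ha^2 .
\]
Taking for $f$ the mollifications of $\chi_A$ gives $\int_A\mu_h\le P_i(A)$ for all $A$ compactly contained in the relative interior of $F_i$. This extends to every $t$ by Lemma~\ref{lem:mu}, and to every $A\subset F_i$ by shrinking $A$ homothetically towards an interior point of $F_i$.
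\end{proof}

\begin{corollary}\label{cor:break}
Let $\varphi(\nu)=|\nu_1|+|\nu_2|+|\nu_3|$, so that $W=[-1,1]^3$, and let $E_0=[-\ell,\ell]\times[-1,1]^2$ with $\ell$ large. Then no weak solution starting from $E_0$ consists of coordinate boxes on an interval $[0,T]$ with $T>0$. Moreover, no sequence of weak solutions starting from $E_0$, with norms $\sigma_n\to\varphi$, converges to the polyhedral flow on such an interval.
\end{corollary}

\begin{proof}
By Theorems~\ref{thm:nec} and~\ref{thm:exist}(ii), it suffices to show that $E_0=K_h$ is not semistable. By \eqref{eq:constr}, the mean of $\mu_h$ is $2$ on the two end facets and $1+1/\ell$ on the four long ones. A competitor that is quadratic in $x_1$ shows that the Dirichlet integral of $\mu_h$ is $O(1/\ell)$.

Let $\bar\mu(x_1)$ be the mean of $\mu_h$ over the boundary of the cross-section at $x_1$. By symmetry, it is also the mean over each of the four sides, and it is even. Its second derivative is constant. The trace and Poincar\'e inequalities on an end facet give $\bar\mu(\ell)=2+O(\ell^{-1/2})$. Therefore
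\[
\bar\mu(x_1)=\frac12+\frac{3x_1^2}{2\ell^2}+O(\ell^{-1/2}).
\]
Let $A$ be the part of a long facet $F_i$ on which $x_1>\ell/2$. Then $P_i(A)=\ell+4$, whereas
\[
\int_A\mu_h\,d\Ha^2=2\int_{\ell/2}^\ell\bar\mu\,dx_1=\frac{11}8\,\ell+O(\ell^{1/2}).
\]
For large $\ell$ this exceeds $P_i(A)$.
\end{proof}

\end{document}
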